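\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\WF}{WF}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Nodal sets on analytic contact manifolds]
{Holomorphic extensions and nodal sets of eigenfunctions on analytic contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

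\begin{abstract}
Let $M$ be a compact real-analytic sub-Riemannian manifold of homogeneous dimension $Q$ whose distribution is contact or, more generally, fat. We prove that the nodal set of an eigenfunction of the sublaplacian with eigenvalue $\lambda$ has $(Q-1)$-dimensional Hausdorff measure between $c\sqrt\lambda$ and $C\lambda$. Both orders occur on the three-sphere. This settles, for these manifolds, the Yau-type conjecture of Eswarathasan and Letrouit. The lower bound comes from a local estimate, linear in the doubling index, which contains the analogue of Nadirashvili's conjecture on $H$-type groups. The proofs rest on holomorphic extension to tubes adapted to the non-isotropic dilations, with bounds that are uniform in the scale.
\end{abstract}

\tableofcontents

\section{Introduction}

On a compact Riemannian manifold, a Laplace eigenfunction with eigenvalue $\lambda$ changes sign at the scale $\lambda^{-1/2}$, and \textit{Yau's conjecture} predicts that its zero set has hypersurface measure comparable to $\sqrt\lambda$. Donnelly and Fefferman \cite{DF} proved this for real-analytic metrics. For smooth metrics the upper bound can fail \cite{OA}, while the lower bound is a theorem of Logunov \cite{Lo}. Logunov deduced it from his solution of \textit{Nadirashvili's conjecture}: a harmonic function vanishing at the centre of the unit ball has a zero set of measure bounded below. Logunov, Priya and Sartori \cite{LPS} improved this bound to $N^{1-\varepsilon}$, where $N$ is the doubling index. Recently Wang \cite{Wa} obtained the sharp linear bound for harmonic functions in $\R^n$, together with a proof of Nadirashvili's conjecture that avoids multiscale analysis.

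In \cite{EL} Eswarathasan and Letrouit began the study of nodal sets for sublaplacians. They proved a Courant-type theorem and the density of the nodal set at the scale $\lambda^{-1/2}$, and showed by example that its measure need not be $O(\sqrt\lambda)$; see \cite{FH,SS} for later work on nodal counts. For an equiregular structure of step $s$ and homogeneous dimension $Q$ they proposed, in place of Yau's bounds,
\begin{equation}\label{conj}
c\sqrt\lambda\le \Ha^{Q-1}(\{u=0\})\le C\lambda^{s/2},
\end{equation}
where the Hausdorff measure is taken for the Carnot--Carath\'eodory distance. To our knowledge the lower bound has remained open even on quotients of the Heisenberg group. The argument of \cite{DF} needs complex growth of order $\exp(C\sqrt\lambda)$, whereas here the growth may be $\exp(C\lambda)$. The argument of \cite{Lo} needs the monotonicity of the frequency, which for sublaplacians is known only under extra hypotheses on the solution \cite{GL}.

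In this paper we prove \eqref{conj}, with $s=2$, on every compact real-analytic manifold with a fat distribution; see Theorem \ref{yau}. This class contains all analytic contact manifolds, in particular compact analytic strictly pseudoconvex CR hypersurfaces, and all compact quotients of $H$-type groups. The lower bound follows from Theorem \ref{local}, which bounds the nodal measure of a local solution from below by its doubling index. The Euclidean counterpart of that theorem is the result of \cite{Wa}, and we claim nothing new for the Euclidean Laplacian.

Our starting point is the work of Roncal and Thangavelu \cite{RT} on $NA$ groups. By passing to an extension problem, they showed that Poisson integrals extend holomorphically in the nilpotent variable to tubes modelled on Kor\'anyi balls, with estimates that are uniform when the tube is dilated. We prove a local version of this on curved manifolds, Theorem \ref{tube}. Gutzmer's formula, their main tool, is not available here. We treat instead the base point, the scale and the eigenvalue as additional variables, and apply microlocal analytic hypoellipticity to a single operator. Uniformity in the scale is what replaces the frequency function: it lets us complexify on whichever small ball the growth of the solution selects.

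The paper has four further sections. Section \ref{sec:tube} contains the extension theorem. In Section \ref{sec:fn} we show that a holomorphic function which grows on the real domain has a large horizontal logarithmic derivative on a set of definite measure. In Section \ref{sec:local} we turn this into many separated zeros. The notion of stable growth, and the plan of counting such zeros with the help of a lemma from \cite{DF}, are due to \cite{LPS}. Eigenfunctions on compact manifolds are treated in Section \ref{sec:global}.

\section{Holomorphic extensions of eigenfunctions of the sublaplacian}\label{sec:tube}

\subsection{Fat structures and rescaled coordinates}

Let $M$ be a connected real-analytic manifold of dimension $n$, without boundary. Let $\D\subset TM$ be an analytic subbundle of rank $d<n$ with an analytic inner product, and let $\mu$ be a measure with positive analytic density. We write $\nabla$ for the horizontal gradient and $\Lc=\operatorname{div}_\mu\nabla$ for the sublaplacian.

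\begin{defn}
The distribution $\D$ is \textit{fat} if, for every $p\in M$ and every non-zero covector $\xi$ annihilating $\D_p$, the form $(X,Y)\mapsto\xi([X,Y])$ is non-degenerate on $\D_p$.
\end{defn}

We assume throughout that $\D$ is fat. For $d=n-1$ this is the contact condition. A fat distribution is bracket generating of step two, and its homogeneous dimension is $Q=2n-d$. We denote by $\dist$ the Carnot--Carath\'eodory distance, by $B(p,r)$ its open balls and by $\Ha^{Q-1}$ the corresponding Hausdorff measure. The Euclidean unit ball of $\R^n$ is $\B$. A \textit{solution} is a smooth real function $u$ satisfying
\[
\Lc u+\lambda u=0
\]
for some $\lambda\ge0$. Its zero set is $Z_u$, and we put
\[
S(p,r)=\sup_{B(p,r)}|u|,\qquad N(p,r)=\log\frac{S(p,2r)}{S(p,r)}.
\]
The centres of all balls lie in a fixed compact subset of $M$. Their radii are below a threshold depending only on that set and on the structure, and constants $c,C$ may depend on the same data.

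Cover the compact set by finitely many relatively compact coordinate patches. Near the closure of each choose an analytic orthonormal frame $X_1,\dots,X_d$ of $\D$, and commutators $T_1,\dots,T_{n-d}$ of these fields completing it to a frame of $TM$. There $\Lc=\sum_j (X_j^2+f_jX_j)$ with analytic $f_j$. For $w=(x,t)\in\R^d\times\R^{n-d}$ let $\delta_rw=(rx,r^2t)$ and
\[
\Phi_p(w)=\exp\Big(\sum_jx_jX_j+\sum_kt_kT_k\Big)(p),\qquad \Phi_{p,r}=\Phi_p\circ\delta_r .
\]
By the ball-box theorem \cite{NSW} there is $a\ge1$ such that
\begin{equation}\label{box}
B(p,r/a)\subset\Phi_{p,r}(\B)\subset B(p,ar),\qquad cr^Q\le\mu(B(p,r))\le Cr^Q .
\end{equation}
The density of $\Phi_{p,r}^*\mu$ on $\B$ is comparable to $r^Q$. Let $X_j^{p,r}$ and $\Lc^{p,r}$ be the pull-backs of $rX_j$ and $r^2\Lc$ under $\Phi_{p,r}$.

\begin{lem}\label{family}
For some $r_1>0$, the coefficients of $X_j^{p,r}$ and $\Lc^{p,r}$ extend analytically in $(w,p,r)$ to $|w|<3$, $|r|<r_1$. For each $0\le r<r_1$ the fields $X_j^{p,r}$ are pointwise independent and span a fat distribution.
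\end{lem}

\begin{proof}
In the chart $\Phi_p$ we have $X_j=\sum_i\alpha_{ji}(p,w)\partial_{x_i}+\sum_k\beta_{jk}(p,w)\partial_{t_k}$, where $\alpha(p,0)$ is the identity and $\beta(p,0)=0$. Hence
\[
X_j^{p,r}=\sum_i\alpha_{ji}(p,\delta_rw)\partial_{x_i}+\sum_kr^{-1}\beta_{jk}(p,\delta_rw)\partial_{t_k}
\]
is analytic across $r=0$, and so is
\[
\Lc^{p,r}=\sum_j\big((X_j^{p,r})^2+r(f_j\circ\Phi_{p,r})X_j^{p,r}\big).
\]
For $r>0$ the last assertion holds by invariance. For $r=0$ we have
\[
X_j^{p,0}=\partial_{x_j}+\sum_{i,k}x_i\,\partial_{x_i}\beta_{jk}(p,0)\,\partial_{t_k}.
\]
Thus $[X_i^{p,0},X_j^{p,0}]=\sum_kc_{ij}^k\partial_{t_k}$, where $[X_i,X_j](p)=\sum_kc_{ij}^kT_k(p)$ modulo $\D_p$. A non-zero covector annihilating all $X_j^{p,0}$ has a non-zero $t$-component, so fatness at $p$ gives the claim.
\end{proof}

In particular, the fields $X_j^{p,r}$ are uniformly bounded on $|w|\le2$. Transplanting a fixed bump function by $\Phi_{p,2ar}$, we obtain smooth functions $0\le\chi_{p,r}\le1$ with
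\begin{equation}\label{cut}
\chi_{p,r}=1\ \text{on }B(p,r),\qquad \operatorname{supp}\chi_{p,r}\subset B(p,2a^2r),\qquad|\nabla\chi_{p,r}|\le C/r .
\end{equation}

\subsection{Extension to tubes at every scale}

Let $\WF_A$ denote the analytic wave front set. We need the following case of the microlocal theorem of Treves and M\'etivier; see also \cite{Ta,Sj}.

\begin{thm}[\cite{Tr,Me}]\label{met}
Let $P$ be a second order differential operator with analytic coefficients on an open subset of a Euclidean space. Suppose that its principal symbol is $q_1^2+\dots+q_d^2$, where the $q_j$ are the symbols of real analytic vector fields. Let $\gamma$ be a non-zero covector at which all $q_j$ vanish, the matrix of Poisson brackets $\{q_i,q_j\}$ is invertible, and the subprincipal symbol of $P$ vanishes. If $U$ is a distribution and $\gamma\notin\WF_A(PU)$, then $\gamma\notin\WF_A(U)$.
\end{thm}

Indeed, near $\gamma$ the characteristic set is a symplectic manifold on which the principal symbol vanishes exactly to second order. The localised operator at $\gamma$ is a harmonic oscillator, hence injective. These are the hypotheses of \cite{Me}, and nothing is required away from $\gamma$.

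We also use two standard facts \cite[Sections 8.5 and 8.6]{Ho}. First, $\WF_A(U)\setminus\WF_A(PU)$ lies in the characteristic set of $P$. Second, suppose that $U(w,w')$ is compactly supported in $w'$ and that $\WF_A(U)$ contains no covector $(w,w';\xi,0)$ with $\xi\ne0$. Then $\int U\,dw'$ is analytic.

\begin{thm}\label{tube}
There are constants $b\ge2a$ and $C$, independent of $p$, $r$ and $\lambda\ge 0$, with the following property. If $u$ is a bounded solution in $B(p,br)$, then $u\circ\Phi_{p,r}$ extends holomorphically to $\{z\in\C^n:|z|<25\}$, and the extension is bounded by
\[
Ce^{\lambda b^2r^2}S(p,br).
\]
\end{thm}

\begin{proof}
We work in one patch and write $\tau=(p,r)$. Let $\mathcal T$ be an open set of parameters on which Lemma \ref{family} applies. Let $\mathcal T_0\subset\mathcal T$ be the product of the closed patch with $[0,r_1/2]$. Denote by $\mathcal S$ the set of all triples $\sigma=(\tau_\sigma,\kappa_\sigma,v_\sigma)$ such that $\tau_\sigma\in\mathcal T_0$, $\kappa_\sigma\ge0$ and
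\[
\Lc^{\tau_\sigma}v_\sigma+\kappa_\sigma v_\sigma=0,\qquad |v_\sigma|\le1\quad\text{in }\B .
\]
We first show that for every $c\in\ell^1(\mathcal S)$ the function
\[
V_c=\sum_\sigma c_\sigma e^{-\lfloor\kappa_\sigma\rfloor}v_\sigma
\]
is analytic in $\B$.

Introduce a variable $y\in\R^2\setminus\{0\}$ with polar angle $s$, so that $\partial_s=y_1\partial_{y_2}-y_2\partial_{y_1}$. For $\kappa\ge0$ and $l=\lfloor\kappa\rfloor$, let $m_\kappa$ be the measure $(2\pi)^{-1}e^{ils}\,ds$ on the circle $|y|=1+\kappa-l$. It satisfies $(-i\partial_s+|y|-1)m_\kappa=\kappa m_\kappa$. On $\B\times\mathcal T\times(\R^2\setminus\{0\})$ consider
\[
P=-\big(\Lc^\tau-i\partial_s+|y|-1\big),\qquad
U_c=\sum_\sigma c_\sigma\,v_\sigma(w)\otimes\boldsymbol\delta_{\tau_\sigma}(\tau)\otimes m_{\kappa_\sigma}(y),
\]
where $\boldsymbol\delta$ denotes a Dirac mass. The series converges in total variation. The operator $P$ has analytic coefficients and contains no derivative in $\tau$, so it annihilates every term. Hence $PU_c=0$.

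Let $\gamma=(w,\tau,y;\xi,0,0)$ with $\xi\ne0$ and $\tau\in\mathcal T_0$. The principal symbol of $P$ is $\sum q_j^2$, where $q_j$ is the symbol of $X_j^\tau$. If some $q_j(\gamma)\ne0$, then $\gamma$ is not characteristic. Otherwise the matrix $\{q_i,q_j\}(\gamma)$ is invertible by Lemma \ref{family}. The subprincipal symbol is a combination of the $q_j$ and of the symbol of $\partial_s$, so it vanishes at $\gamma$, and Theorem \ref{met} applies. In both cases $\gamma\notin\WF_A(U_c)$.

The function $\phi(y)=\sum_{j\in\mathbb Z}e^{-|j|}e^{-ijs}$ is analytic for $y\neq0$, and $\int\phi\,dm_\kappa=e^{-\lfloor\kappa\rfloor}$. Since $U_c$ is compactly supported in $(\tau,y)$, it follows that $V_c=\int\phi\,U_c\,d\tau\,dy$ is analytic.

For $\nu\in\mathbb N$ let $E_\nu$ be the set of $c\in\ell^1(\mathcal S)$ such that $|\partial^\alpha V_c|\le\nu^{|\alpha|+1}\alpha!$ on $|w|<1/2$ for all $\alpha$. These sets are convex and symmetric, and they cover $\ell^1(\mathcal S)$. They are closed, because $c\mapsto V_c$ is continuous into $L^\infty(\B)$. By Baire's theorem some $E_\nu$ contains a ball about the origin. Testing on the unit vectors of $\ell^1(\mathcal S)$ gives
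\[
|\partial^\alpha v_\sigma(w)|\le Ce^{\kappa_\sigma}\nu^{|\alpha|}\alpha!,\qquad |w|<1/2,\quad\sigma\in\mathcal S .
\]
Thus each $v_\sigma$ extends holomorphically to $|z|<\varepsilon:=1/(2\nu)$, with the bound $Ce^{\kappa_\sigma}$.

Now put $b'=25/\varepsilon$ and $b=ab'$. By \eqref{box} the estimate applies to $v=u\circ\Phi_{p,b'r}/S(p,br)$, with $\kappa=\lambda(b'r)^2$. It remains to observe that $\Phi_{p,r}=\Phi_{p,b'r}\circ\delta_{1/b'}$ and $|\delta_{1/b'}z|\le|z|/b'$.
\end{proof}

\begin{rem}
The number $25$ is only a convenient normalisation. On the Heisenberg group $\Phi_{p,r}(w)=p\cdot\delta_rw$, and the union over $p$ of the complex domains in Theorem \ref{tube} is comparable to the tube $\Omega_r$ of \cite{RT}.
\end{rem}

\section{Growth and logarithmic derivatives of holomorphic functions}\label{sec:fn}

In this section constants depend only on $n$, unless stated otherwise.

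\subsection{Functions of one variable}

Let $I=[-1,1]$. We call $g$ \textit{admissible} if it is holomorphic in $|\zeta|<8$, real on the real axis, and satisfies $|g|\le1$.

\begin{lem}\label{one}
Let $g$ be admissible with $\max_I|g|\ge e^{-q}$, where $q\ge1$. Then $g=\pm Pe^h$ in $|\zeta|<4$. Here $P$ is a monic real polynomial with zeros $z_j$ in $|\zeta|\le4$, the function $h$ is holomorphic and real on the real axis, and
\begin{equation}\label{fact}
\deg P\le Cq,\qquad |h|+|h'|\le Cq\quad\text{for }|\zeta|\le3 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $\int_I|\log|g||\le Cq$, and for real $|\eta|\le1$,
\[
\int_I\big|\log|g(t+\eta)|-\log|g(t)|\big|\,dt\le Cq|\eta|^{1/2};
\]
\item[(ii)] $|\{t\in I:|g'(t)|>y|g(t)|\}|\le Cq/y$ for $y>0$;
\item[(iii)] for $0<\rho\le1$ and $y\ge1$,
\[
\Big|\Big\{t\in I:\max_{|\zeta|\le\rho}|g(t+\zeta)|>e^{3y^2}|g(t)|\Big\}\Big|\le Cq\rho/y .
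\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $t_0\in I$ with $|g(t_0)|\ge e^{-q}$, and form $P$ from the zeros of $g$ in $|\zeta|\le4$. Jensen's formula about $t_0$ bounds $\deg P$. Since $|P|\ge1$ on $|\zeta|=6$, we have $\Re h\le0$. Also $|h(t_0)|\le q+\deg P\cdot\log5$, so the Borel--Carath\'eodory inequality gives \eqref{fact}. Part (i) follows by treating $h$ and each factor of $P$ separately.

On the real line, $P'/P=\sum_j\Re(t-z_j)^{-1}$ is $\pi$ times the Hilbert transform of a positive measure of mass $\deg P$. This measure is a sum of Poisson kernels and Dirac masses. Kolmogorov's weak type inequality gives
\begin{equation}\label{weak}
|\{t\in\R:|P'(t)/P(t)|>y\}|\le Cq/y .
\end{equation}
This proves (ii) when $y\ge2\max_I|h'|$. For smaller $y$ the claim is trivial.

For (iii) put $\Sigma(t)=\sum_j|t-z_j|^{-2}$. The inequality $|1+\omega|\le\exp(\Re\omega+|\omega|^2/2)$ gives, for $|\zeta|\le\rho$,
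\[
\log\frac{|g(t+\zeta)|}{|g(t)|}\le\rho\Big|\frac{P'(t)}{P(t)}\Big|+\frac{\rho^2}2\Sigma(t)+C_0q\rho .
\]
We may assume $C_0q\rho\le y$, since otherwise there is nothing to prove. Let $\eta=\rho/y$. Outside the intervals $|t-\Re z_j|<\eta$, the integral of $\Sigma$ is at most $2\deg P/\eta$. Hence $|\{\Sigma>\eta^{-2}\}|\le4\eta\deg P$. By this and \eqref{weak}, the right hand side above is at most $y+y^2/2+y\le3y^2$ outside a set of measure $Cq\eta$.
\end{proof}

The next lemma, in the spirit of the theorem of F. and M. Riesz, says that a limit of normalised logarithms cannot be a staircase.

\begin{lem}\label{rigid}
Let $g_k$ be admissible and $N_k\ge1$. Suppose that $N_k^{-1}\log|g_k|\to\psi$ in $L^1(I)$ and that $g_k'/(N_kg_k)\to0$ in measure on $I$. Then $\psi$ is constant almost everywhere.
\end{lem}

\begin{proof}
In this proof constants may depend on the sequence. Boundedness in $L^1(I)$ shows that Lemma \ref{one} applies to $g_k$ with $q=CN_k$. Move the zeros of the polynomial factor into the closed lower half-plane by setting $w_j=\Re z_j-i|\Im z_j|$. On the half-disc $D^+=\{|\zeta|<1,\ \Im\zeta>0\}$ define
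\[
H_k(\zeta)=N_k^{-1}\Big(\sum_j\log(\zeta-w_j)+h_k(\zeta)\Big).
\]
On $I$, away from the zeros, $\Re H_k=N_k^{-1}\log|g_k|$ and $\Re H_k'=g_k'/(N_kg_k)$. By \eqref{fact} the $H_k$ are locally bounded in $D^+$, so we may assume that $H_k\to H$ locally uniformly.

Each $(\zeta-w_j)^{-1}$ has negative imaginary part in $D^+$. Hence $\Im H_k'\le c_0-1$ for some $c_0$. The functions $W_k=(H_k'-ic_0)^{-1}$ are therefore holomorphic near $\overline{D^+}$ and bounded by $1$ on $D^+$. On $I$ we have
\[
|\Re W_k|\le\min(1,|\Re H_k'|)\to0\quad\text{in }L^1(I).
\]
It follows that $W=(H'-ic_0)^{-1}$ has $|\Re W|$ bounded by the harmonic measure of the semicircle in $D^+$. By Schwarz reflection, $W$ extends holomorphically to the unit disc and is purely imaginary on $(-1,1)$. As $W\not\equiv0$, the function $H'$ extends meromorphically and is purely imaginary there too.

A pole of $H'$ at $t_0\in(-1,1)$ would have leading term $i\gamma(\zeta-t_0)^{-l}$ with $\gamma\in\R\setminus\{0\}$. Since $\cos l\theta$ takes both signs on $(0,\pi)$, this contradicts $\Im H'\le c_0-1$ in $D^+$. Thus $H$ extends holomorphically across $(-1,1)$, and $\Re H$ is constant on this interval.

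Finally, for $\Im w\le0$ and $y>0$, the function $\log|t+iy-w|-\log|t-w|$ is non-negative and has integral $\pi y$ over $\R$. For a compact interval $J\subset(-1,1)$ and small $y$ we thus have
\[
\int_J\big|\Re H_k(t+iy)-N_k^{-1}\log|g_k(t)|\big|\,dt\le Cy .
\]
Letting $k\to\infty$ and then $y\to0$ gives $\psi=\Re H$ almost everywhere on $J$.
\end{proof}

\subsection{Functions of several variables}

\begin{defn}
For $N\ge1$, let $\F(N)$ be the class of holomorphic functions $F$ on $\{z\in\C^n:|z|<25\}$ which are real at real points and satisfy $|F|\le1$ and $\sup_\B|F|\ge e^{-N}$.
\end{defn}

We use two inequalities of Remez type. Let $P$ be a real polynomial of degree at most $\nu$. If $J$ is an interval, $E\subset J$ and $|E|\ge(1-\sigma)|J|$, the classical inequality gives
\begin{equation}\label{remez}
\max_J|P|\le\Big(\frac{1+\sqrt\sigma}{1-\sqrt\sigma}\Big)^{\nu}\sup_E|P| .
\end{equation}
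In $n$ variables, if $E\subset\B$ and $|E|\ge|\B|/2$, then by \cite{BG}
\begin{equation}\label{bg}
\sup_\B|P|\le(8n)^\nu\sup_E|P| .
\end{equation}
Parts (iii) and (iv) of the next lemma go back to \cite{DF}. We write $\Ha_e^{n-1}$ for the Euclidean Hausdorff measure and $\nabla_e$ for the Euclidean gradient.

\begin{lem}\label{several}
Let $F\in\F(N)$ and $\varphi=N^{-1}\log|F|$. Then:
\begin{enumerate}
\item[(i)] $\int_{|x|<2}|\varphi|\le C$, and $\int_\B|\varphi(x+h)-\varphi(x)|\,dx\le C|h|^{1/2}$ for real $|h|\le1$;
\item[(ii)] $|\{x\in\B:|\nabla_eF|>yN|F|\}|\le C/y$ for $y>0$;
\item[(iii)] for $0<\rho\le1/(16n)$ and $y\ge1$,
\[
\Big|\Big\{x\in\B:\max_{|h|\le\rho}|F(x+h)|>2e^{3y^2}|F(x)|\Big\}\Big|\le CN\rho/y ;
\]
\item[(iv)] $\Ha_e^{n-1}(\{F=0\}\cap\B)\le CN$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $x_0\in\overline\B$ with $|F(x_0)|\ge e^{-N}$. Apply Lemma \ref{one}(i) to $F(x_0+3\zeta\theta)$ for each real unit vector $\theta$, and integrate in polar coordinates. This gives the first bound in (i).

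For $x'\in\theta^\perp\cap\B$, the function $g(\zeta)=F(x'+\zeta\theta)$ satisfies the hypothesis of Lemma \ref{one} with $q=1+\int_I|\log|g||$, whenever this is finite. By the bound just proved, $\int q\,dx'\le CN$. The segments $x'+I\theta$ cover $\B$, so integration in $x'$ gives the rest of (i), and (ii). The number of zeros on each segment is at most $Cq$. The zero set of $F$ is contained in countably many smooth hypersurfaces, so the integral geometric formula \cite[3.2.26]{Fe} gives (iv).

For (iii) put $\rho'=16n\rho$. Call $\theta$ good for $x$ if $|F(x+\zeta\theta)|\le e^{3y^2}|F(x)|$ for all complex $|\zeta|\le\rho'$. By Lemma \ref{one}(iii) and Fubini's theorem, at least half of the directions are good for every $x\in\B$ outside a set of measure $CN\rho/y$. For such $x$, expand $F(x+h)=\sum_\nu P_\nu(h)$ in homogeneous polynomials. Cauchy's inequality gives $|P_\nu|\le e^{3y^2}|F(x)|(\rho')^{-\nu}$ on the cone of good directions in $\B$. By \eqref{bg} and homogeneity, $|P_\nu(h)|\le2^{-\nu}e^{3y^2}|F(x)|$ for $|h|\le\rho$. Summing in $\nu$ finishes the proof.
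\end{proof}

\begin{prop}\label{key}
Let $Y_1,\dots,Y_d$ be bracket generating analytic vector fields on $\B$, each without zeros. Let $F_k\in\F(N_k)$, and suppose that $Y_jF_k/(N_kF_k)\to0$ in measure on $\B$ for every $j$. Then, for every $0<\vartheta<1/2$,
\[
\lim_{k\to\infty}\frac1{N_k}\log\frac{\max_{|x|\le1/2}|F_k|}{\max_{|x|\le\vartheta}|F_k|}=0,
\]
the maxima being taken over real points.
\end{prop}

\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. By Lemma \ref{several}(i) and the Kolmogorov--Riesz theorem, we may assume that $\varphi_k=N_k^{-1}\log|F_k|$ converges in $L^1_{\rm loc}(\B)$ to some $\varphi$.

Fix $j$ and a point of $\B$. Near this point use the flow-box coordinates $\Psi(t,x')=\exp(\eta tY_j)(x')$, where $t\in I$ and $x'$ lies in a small transversal. If $\eta$ is small, $\Psi$ extends holomorphically to $|t|<8$, and the functions $g_k=F_k\circ\Psi(\cdot,x')$ are admissible. By Fubini's theorem, along a further subsequence they satisfy the hypotheses of Lemma \ref{rigid} for almost every $x'$, with $\psi=\varphi\circ\Psi(\cdot,x')$. Hence $Y_j\varphi=0$ in the sense of distributions. All commutators of the $Y_j$ then annihilate $\varphi$, so $\varphi$ equals a constant $\varphi_0$. Averaging over $|x|\le\vartheta$ gives $\liminf_k\max_{|x|\le\vartheta}\varphi_k\ge\varphi_0$.

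It remains to show that $\limsup_k\max_{|x|\le1/2}\varphi_k\le\varphi_0$. Suppose instead that $\varphi_k(x_k)\ge\varphi_0+3\eta$ for infinitely many $k$, with $|x_k|\le1/2$ and $\eta>0$. For a unit vector $\theta$, factorise $F_k(x_k+\zeta\theta)=\pm Pe^h$ by Lemma \ref{one}, with $q=(1+|\varphi_0|)N_k$. By \eqref{fact} there are $r\le1/4$ and $\sigma>0$, independent of $k$ and $\theta$, such that $|h(t)-h(0)|\le\eta N_k$ on $[0,r]$ and the factor in \eqref{remez} is at most $e^{\eta N_k/2}$.

By \eqref{remez}, the set of $t\in[0,r]$ with $|P(t)|<e^{-\eta N_k}|P(0)|$ has measure less than $(1-\sigma)r$. On its complement, $\varphi_k(x_k+t\theta)\ge\varphi_0+\eta$. Integrating over $\theta$, we find that $\varphi_k\ge\varphi_0+\eta$ on a subset of $\{|x|\le3/4\}$ of measure at least $|\B|(\sigma r)^n$. This contradicts the convergence in $L^1_{\rm loc}$.
\end{proof}

\section{Nodal sets of local solutions}\label{sec:local}

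In this section we fix $A\ge0$ and allow the constants to depend on it.

\subsection{Solutions with bounded doubling index}

We recall two facts about H\"ormander vector fields. The first is the Poincar\'e inequality \cite{Je,GN}: for $B=B(p,\rho)$ and smooth $f$ with mean $f_B$,
\begin{equation}\label{poin}
\int_B|f-f_B|\,d\mu\le C\rho\int_B|\nabla f|\,d\mu .
\end{equation}
The second is the scale invariant Harnack inequality \cite{CDG}, which we apply to $\Lc+\partial_s^2$ on $M\times\R$. After chaining along horizontal curves issuing from $p$, it reads as follows. If $W\ge0$ and $(\Lc+\partial_s^2)W=0$ in $B(p,4\rho/3)\times(-\rho,\rho)$, then
\begin{equation}\label{harn}
W(x,0)\le CW(x',0),\qquad x,x'\in B(p,\rho).
\end{equation}

\begin{lem}\label{basic}
Let $u$ be a solution in $B(p,\rho)$, with $\lambda\rho^2\le A$.
\begin{enumerate}
\item[(i)] We have $\rho|\nabla u(p)|\le CS(p,\rho)$.
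\item[(ii)] If $u$ has no zero in $B(p,\rho)$, then $\rho|\nabla u(p)|\le C|u(p)|$.
\item[(iii)] If $u$ is a solution in $B(p,2\rho)$ with a zero in $B(p,\rho)$, then the suprema of $u$ and of $-u$ over $B(p,4\rho/3)$ are both at least $cS(p,\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Theorem \ref{tube} with $r=\rho/b$ and Cauchy's inequality. The function $U(x,s)=u(x)e^{\sqrt\lambda s}$ is annihilated by $\Lc+\partial_s^2$. Applying \eqref{harn} to $|U|$ with radius $3\rho/4$, and then (i), gives (ii).

For (iii) let $m=\sup_{B(p,4\rho/3)}u\ge0$. Apply \eqref{harn} to $W=me^{\sqrt A}-U$, with $x'$ the zero of $u$. We obtain $-u\le Cm$ on $B(p,\rho)$, and so $S(p,\rho)\le Cm$. The same argument applies to $-u$.
\end{proof}

\begin{lem}\label{bounded}
Let $u\not\equiv0$ be a bounded solution in $B(p,2\rho)$, with $\lambda\rho^2\le A$. Suppose that $u$ has a zero in $B(p,\rho)$ and that $N(p,\rho)\le N_1$. Then
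\[
\Ha^{Q-1}(Z_u\cap B(p,2\rho))\ge c(N_1)\rho^{Q-1}.
\]
\end{lem}

\begin{proof}
Normalise $S(p,\rho)=1$ and put $B=B(p,5\rho/3)$. By Lemma \ref{basic} there are points $x_\pm\in B(p,4\rho/3)$ with $\pm u(x_\pm)\ge c$, and $|\nabla u|\le Ce^{N_1}/\rho$ on $B$. Hence $\pm u>0$ on balls $B(x_\pm,2\eta\rho)\subset B$, where $\eta=\eta(N_1)>0$.

Let $h=\Ha^{Q-1}(Z_u\cap\overline B)$, which we may assume finite. Given $\varepsilon>0$, cover the compact set $Z_u\cap\overline B$ by finitely many balls $B(x_i,r_i)$ centred on it, with $r_i<\varepsilon$ and $\sum r_i^{Q-1}\le Ch+\varepsilon$. The function
\[
f=\mathbf 1_{\{u>0\}}\prod_i(1-\chi_{x_i,r_i})
\]
is smooth near $\overline B$. By \eqref{box} and \eqref{cut}, $\int_B|\nabla f|\,d\mu\le C(h+\varepsilon)$. For small $\varepsilon$ we have $f=1$ on $B(x_+,\eta\rho)$ and $f=0$ on $B(x_-,\eta\rho)$. So \eqref{poin} gives $(\eta\rho)^Q\le C\rho(h+\varepsilon)$, and we let $\varepsilon\to0$.
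\end{proof}

\subsection{Solutions with stable growth}

Put $\Lambda=4ab$, with $a$ as in \eqref{box} and $b$ as in Theorem \ref{tube}.

\begin{prop}\label{stable}
For every $K\ge1$ there are $c,N_0>0$ with the following property. Let $u\not\equiv 0$ be a bounded solution in $B(p,\Lambda r)$, with $\lambda\Lambda^2r^2\le A$, and let $N=N(p,r)$. If $N\ge N_0$ and $S(p,\Lambda r)\le e^{KN}S(p,r)$, then
\[
\Ha^{Q-1}(Z_u\cap B(p,\Lambda r))\ge cNr^{Q-1}.
\]
\end{prop}

\begin{proof}
Let $R=4ar$ and $\Phi=\Phi_{p,R}$. By \eqref{box} there is a fixed $\vartheta>0$ such that
\[
\Phi(\{|w|\le\vartheta\})\subset B(p,r),\qquad B(p,2r)\subset\Phi(\{|w|\le1/2\}).
\]
Since $bR=\Lambda r$, Theorem \ref{tube} shows that for large $N_0$ the function $F=u\circ\Phi/(Ce^AS(p,\Lambda r))$ belongs to $\F((K+1)N)$. Moreover,
\begin{equation}\label{grow}
\max_{|w|\le1/2}|F|\ge e^N\max_{|w|\le\vartheta}|F| .
\end{equation}

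We claim that there is $\delta>0$, independent of $u,p,r$ and $\lambda$, such that the set
\[
G=\Big\{w\in\B:\ \sum_j|X_j^{p,R}F|>\delta N|F|\Big\}
\]
has measure at least $\delta$. Otherwise we obtain sequences $F_k,N_k,p_k,R_k$ for which $X_j^{p_k,R_k}F_k/(N_kF_k)\to0$ in measure for each $j$. We may assume that the $p_k$ lie in one patch and that $(p_k,R_k)$ converges, possibly with $R_k\to0$. By Lemma \ref{family}, the fields $X_j^{p_k,R_k}$ converge uniformly on $\B$ to analytic, bracket generating fields $Y_j$ without zeros. By Lemma \ref{several}(ii), also $Y_jF_k/(N_kF_k)\to0$ in measure. Proposition \ref{key} now contradicts \eqref{grow}, and the claim follows.

For $x\in\Phi(G)$ we have $R|\nabla u(x)|>\delta N|u(x)|/\sqrt d$. Put $\rho=C_1R/(\delta N)$ with $C_1$ a large fixed constant. If $N_0$ is large, then $2\rho\le aR$, and so $B(x,2\rho)\subset B(p,2aR)\subset B(p,\Lambda r)$. By Lemma \ref{basic}(ii), $u$ has a zero in $B(x,\rho)$.

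The fields $X_j^{p,R}$ are uniformly bounded on $|w|\le2$. Hence, for $w\in\B$ and $N_0$ large,
\[
B(\Phi(w),2\rho)\subset\Phi(\{w':|w'-w|\le C_2\rho/R\}).
\]
Apply Lemma \ref{several}(iii) with the radius $C_2\rho/R=C_1C_2/(\delta N)$ and with $y$ a large multiple of $(K+1)/\delta^2$. The exceptional set then has measure at most $\delta/2$. So there is $G'\subset G$ with $|G'|\ge\delta/2$ such that
\[
S(x,2\rho)\le2e^{3y^2}|u(x)|,\qquad x\in\Phi(G').
\]
In particular, Lemma \ref{bounded} applies about each point of $\Phi(G')$, with $N_1=3y^2+\log2$.

Since $\mu(\Phi(G'))\ge c\delta R^Q$, a maximal $4\rho$-separated subset of $\Phi(G')$ has at least $c\delta(R/\rho)^Q$ points. The balls of radius $2\rho$ about these points are disjoint, and each carries nodal measure at least $c(N_1)\rho^{Q-1}$. The total is at least $cR^Q/\rho\ge cNr^{Q-1}$, with $c$ depending on $K$.
\end{proof}

\subsection{A theorem of Nadirashvili type}

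We now remove the assumption of stable growth. The ball on which it holds is found by a point selection of the kind familiar from blow-up arguments.

\begin{thm}\label{local}
Let $M$ carry a real-analytic fat structure, and let $\mathcal K\subset M$ be compact. There is $\rho_0>0$, and for each $A\ge0$ there is $c>0$, such that the following holds. Let $p\in\mathcal K$, $0<\rho\le\rho_0$ and $0\le\lambda\rho^2\le A$. If $u\not\equiv0$ is a real solution of $\Lc u+\lambda u=0$ in $B(p,4\rho)$ which has a zero in $B(p,\rho)$, then
\[
\Ha^{Q-1}(Z_u\cap B(p,4\rho))\ge c\,\rho^{Q-1}\big(1+N(p,\rho)\big).
\]
\end{thm}

\begin{proof}
We use the preceding results for centres in a compact neighbourhood of $\mathcal K$, and with $3A$ in place of $A$. For $x\in\Omega=B(p,3\rho)$ put
\[
r(x)=\frac{3\rho-\dist(p,x)}{2\Lambda},\qquad \Theta(x)=r(x)^{Q-1}N(x,r(x)),\qquad\Theta^*=\sup_\Omega\Theta .
\]
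The function $u$ is analytic by Theorem \ref{tube}, so its order of vanishing is bounded on $\overline\Omega$. Also $B(x,r)$ contains a coordinate ball of radius $cr^2$. Hence $S(x,r(x))\ge c_ur(x)^{k_u}$, with constants depending on $u$. It follows that $\Theta^*<\infty$.

If $\dist(x,x')\le r(x)/2$, then $r(x')\le3r(x)/2$, and so $B(x',r(x'))\subset B(x,2r(x))$. Therefore
\[
S(x',r(x'))\le\exp\big(\Theta^*r(x)^{1-Q}\big)\,S(x,r(x)).
\]
Suppose now that $x$ and $x'$ are joined by a horizontal curve of length at most $\ell$ along which $r(\cdot)\ge r_*$. Cutting the curve into pieces of length at most $r_*/2$, we obtain
\begin{equation}\label{chain}
|u(x')|\le\exp\big((2\ell/r_*+1)\,\Theta^*r_*^{1-Q}\big)\,S(x,r(x)).
\end{equation}

First take $x=p$ and $x'\in B(p,2\rho)$, with $\ell=2\rho$ and $r_*=\rho/(2\Lambda)$. As $r(p)\le\rho$, this gives
\begin{equation}\label{NTheta}
N(p,\rho)\le C_3\Theta^*\rho^{1-Q}.
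\end{equation}
Next choose $x_0$ with $\Theta(x_0)\ge\Theta^*/2$, and let $r=r(x_0)$. For $x'\in B(x_0,\Lambda r)$ we may take $\ell=\Lambda r$ and $r_*=r/2$ in \eqref{chain}. Thus
\[
S(x_0,\Lambda r)\le e^{KN(x_0,r)}S(x_0,r),\qquad K=2^Q(4\Lambda+1).
\]
Let $N_0$ be the constant of Proposition \ref{stable} for this $K$. Since $r\le\rho$, \eqref{NTheta} gives $N(x_0,r)\ge N(p,\rho)/(2C_3)$.

If $N(p,\rho)\ge2C_3N_0$, then Proposition \ref{stable} applies in $B(x_0,\Lambda r)\subset\Omega$ and yields
\[
\Ha^{Q-1}(Z_u\cap\Omega)\ge c\,\Theta(x_0)\ge c\,\Theta^*/2\ge c'\rho^{Q-1}N(p,\rho).
\]
If $N(p,\rho)<2C_3N_0$, the theorem follows from Lemma \ref{bounded}.
\end{proof}

\begin{rem}
The horizontal distribution of an $H$-type group is analytic and fat. By translations and dilations, Theorem \ref{local} holds on such a group for all $p$ and all $\rho>0$. For $\lambda=0$ it contains the analogue of Nadirashvili's conjecture. The linear dependence on $N$ is sharp. On the first Heisenberg group, $\Re(x_1+ix_2)^k$ is harmonic, has doubling index $k\log2$ at the origin, and vanishes on $k$ congruent vertical planes.
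\end{rem}

\section{Nodal sets of eigenfunctions on compact manifolds}\label{sec:global}

\subsection{The two-sided estimate}

When $M$ is compact, $-\Lc$ has discrete spectrum, and we can state our main result.

\begin{thm}\label{yau}
Let $M$ be a compact connected real-analytic manifold without boundary. Let it carry an analytic sub-Riemannian structure with fat distribution and an analytic positive density. There are $c,C>0$ such that every real eigenfunction $u$ of $-\Lc$ with eigenvalue $\lambda>0$ satisfies
\[
c\sqrt\lambda\le\Ha^{Q-1}(Z_u)\le C\lambda .
\]
\end{thm}

\begin{proof}
We begin with the lower bound. The density of the nodal set is proved in \cite{EL}, and we recall the short argument. If $u$ has no zero in $B(p,\rho)$ and $\chi\in C_c^\infty(B(p,\rho))$, then
\[
\lambda\int\chi^2\,d\mu=\int\nabla u\cdot\nabla(\chi^2/u)\,d\mu\le\int|\nabla\chi|^2\,d\mu .
\]
Taking $\chi$ from \eqref{cut} gives $\lambda\rho^2<A$ for a fixed constant $A$.

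If $\lambda\ge A\rho_0^{-2}$, every ball of radius $\rho=\sqrt{A/\lambda}$ therefore contains a zero. By analyticity, $u$ vanishes identically on no ball. There are at least $c\rho^{-Q}$ disjoint balls of radius $4\rho$ in $M$. Applying Theorem \ref{local} in each gives $\Ha^{Q-1}(Z_u)\ge c/\rho\ge c'\sqrt\lambda$. If $\lambda<A\rho_0^{-2}$, we apply Theorem \ref{local} with $\rho=\rho_0$ about one zero of $u$, which exists because $\int u\,d\mu=0$.

For the upper bound we follow the scheme of \cite{DF}. Normalise $\max_M|u|=1$, fix a small $r$, and put
\[
m(p)=-\log\sup_{\Phi_{p,r}(\B)}|u| .
\]
By Theorem \ref{tube}, a constant multiple of $u\circ\Phi_{p,r}$, with factor at most $1$, belongs to $\F(N_p)$ with $N_p=m(p)+C(1+\lambda)$. If $\dist(p,p')<r/(2a)$, then $\Phi_{p,r}(\B)\cap\Phi_{p',r}(\B)$ contains $B(p',r/(2a))$, whose measure is bounded below. By Lemma \ref{several}(i), this ball contains a point where $|u|\ge e^{-CN_p}$. Hence
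\[
m(p')\le C\big(m(p)+1+\lambda\big).
\]
Now $m$ vanishes at a maximum point of $|u|$, and any point of $M$ is reached from there in a bounded number of such steps. So $N_p\le C(1+\lambda)$ for all $p$. This is also a case of the tunnelling estimates of \cite{LL}.

Fix an auxiliary Riemannian metric, with Hausdorff measure $\Ha^{n-1}_e$. Lemma \ref{several}(iv), applied in finitely many charts, gives $\Ha_e^{n-1}(Z_u)\le C(1+\lambda)$. This is at most $C'\lambda$, since the positive eigenvalues are bounded away from zero.

It remains to check that $\Ha^{Q-1}\le C\Ha_e^{n-1}$. Let $E$ have Riemannian diameter at most $\eta$, with $\eta$ small. Its $\eta$-neighbourhood for $\dist$ lies in a Riemannian ball of radius $C\eta$. By \eqref{box}, a maximal $\eta$-separated subset of $E$ for $\dist$ has at most $C\eta^{n-Q}$ points. The balls of radius $\eta$ about these points cover $E$ and contribute at most $C\eta^{n-Q}\eta^{Q-1}=C\eta^{n-1}$. This completes the proof.
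\end{proof}

\subsection{Sharpness on the sphere}

Consider $\mathbb S^3\subset\C^2$ with its standard contact structure, so that $Q=4$. Here $\Lc=\Delta_{\mathbb S^3}-T^2$, where $T$ generates the rotations $z\mapsto e^{i\theta}z$. Spherical harmonics of bidegree $(j,k)$ are eigenfunctions of $-\Lc$ with eigenvalue $4jk+2(j+k)$. Therefore
\[
u_k=\Re z_1^k\quad\text{and}\quad v_k=\Re(z_1\bar z_2)^k
\]
have eigenvalues $2k$ and $4k(k+1)$ respectively.

The nodal set of $u_k$ is the union of $k$ images of $Z_{u_1}$ under the isometries $(z_1,z_2)\mapsto(e^{i\theta}z_1,z_2)$. The same holds for $v_k$ and $Z_{v_1}$. These images meet only along the circles $z_1=0$ and $z_2=0$, which have Hausdorff dimension two. Hence
\[
\Ha^3(Z_{u_k})=k\,\Ha^3(Z_{u_1})\asymp\lambda,\qquad\Ha^3(Z_{v_k})=k\,\Ha^3(Z_{v_1})\asymp\sqrt\lambda .
\]
Neither exponent in Theorem \ref{yau} can therefore be improved. Examples of this kind for the Heisenberg sublaplacian appear in \cite{EL}.

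We close by noting the limits of the method. Analyticity and fatness are both needed in our proof of Theorem \ref{tube}, and without fatness local solutions need not be analytic. We make no claim about \eqref{conj} for structures which are only smooth, or which are not fat.

\begin{thebibliography}{99}

\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. \textbf{7} (1973), 345--356.

\bibitem{CDG} L. Capogna, D. Danielli and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations \textbf{18} (1993), 1765--1794.

\bibitem{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93} (1988), 161--183.

\bibitem{EL} S. Eswarathasan and C. Letrouit, \emph{Nodal sets of eigenfunctions of sub-Laplacians}, Int. Math. Res. Not. (2023); arXiv:2301.11075.

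\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FH} R. L. Frank and B. Helffer, \emph{On Courant and Pleijel theorems for sub-Riemannian Laplacians}, arXiv:2402.13953.

\bibitem{GL} N. Garofalo and E. Lanconelli, \emph{Frequency functions on the Heisenberg group, the uncertainty principle and unique continuation}, Ann. Inst. Fourier \textbf{40} (1990), 313--356.

\bibitem{GN} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. \textbf{49} (1996), 1081--1144.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. \textbf{53} (1986), 503--523.

\bibitem{LL} C. Laurent and M. L\'eautaud, \emph{Tunneling estimates and approximate controllability for hypoelliptic equations}, Mem. Amer. Math. Soc. \textbf{276} (2022).

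\bibitem{Lo} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. \textbf{187} (2018), 241--262.

\bibitem{LPS} A. Logunov, L. Priya and A. Sartori, \emph{Almost sharp lower bound for the nodal volume of harmonic functions}, arXiv:2303.07165.

\bibitem{Me} G. M\'etivier, \emph{Analytic hypoellipticity for operators with multiple characteristics}, Comm. Partial Differential Equations \textbf{6} (1981), 1--90.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{OA} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, 2026.

\bibitem{RT} L. Roncal and S. Thangavelu, \emph{Holomorphic extensions of eigenfunctions on $NA$ groups}, arXiv preprint, 2020.

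\bibitem{SS} I. Silvestre-Rosell\'o and V. Stojisavljevi\'c, \emph{Coarse nodal counts on sub-Riemannian manifolds}, arXiv:2608.01446.

\bibitem{Sj} J. Sj\"ostrand, \emph{Analytic wavefront sets and operators with multiple characteristics}, Hokkaido Math. J. \textbf{12} (1983), 392--433.

\bibitem{Ta} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem}, Acta Math. \textbf{145} (1980), 177--204.

\bibitem{Tr} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem}, Comm. Partial Differential Equations \textbf{3} (1978), 475--642.

\bibitem{Wa} Z. Wang, \emph{Sharp lower bounds for the volumes of nodal and positivity sets of harmonic functions}, arXiv:2609.11444.

\end{thebibliography}

\end{document}
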